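\documentclass{article}
\usepackage{geometry,mathtools,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Vc}{\mathcal V_m}
\newcommand{\Dc}{\mathcal D}
\newcommand{\BF}{\mathcal{BF}_m}
\newcommand{\Mb}{\mathbf M}
\newcommand{\Eb}{\mathbf E}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\rest}{\llcorner}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Span}{span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
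\title{The sharp density threshold for the boundary regularity of Brakke flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that an integral Brakke flow with boundary, of any dimension and codimension, is regular in a backward neighborhood of every boundary point where its Gaussian density is smaller than one. No flatness is assumed, and the constant is optimal. The flow is $C^{1,\alpha}$ when the boundary is $C^{1,\alpha}$, and it is $C^1$ when the boundary is $C^{1,\mathrm{Dini}}$. The Dini condition cannot be dropped. The main step is an inequality for shrinkers with linear boundary, which also gives the optimal density threshold in Allard's boundary regularity theorem for integral varifolds.
\end{abstract}

\section{Introduction}
In this paper, we determine how much density a mean curvature flow needs in order to be singular at its boundary. We work with White's \emph{integral Brakke flows with boundary} \cite{W1}. These are families $\{M_t\}$ of $m$-dimensional integral varifolds in $\RR^d$ that satisfy Brakke's inequality and whose singular first variation is at most $\Hc^{m-1}\rest\Gamma$, for a fixed submanifold $\Gamma$. The definitions are recalled in Section~\ref{s:prelim}.

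Gasparetto \cite[Theorem 7.1]{G} proved an $\eps$-regularity theorem for these flows. He assumes that $\Gamma$ is $C^{1,\alpha}$, that the flow stays in a thin neighborhood of a half-plane, and that its initial Gaussian density ratio is at most $3/4$. He concludes that the flow is $C^{1,\beta}$ up to the boundary, for some small $\beta$. Our main result (Theorem~\ref{t:final}) removes the flatness assumption and is optimal in the density, in the exponent and in the class of boundaries. Without the estimates, it reads as follows. Here $\Sigma$ is the space-time track of the flow and $\Sigma_t$ is its slice at time $t$.

\begin{theorem}[Regularity below density one]\label{t:intro}
Let $0<\delta\le1/2$ and $0<\Lambda\le\delta/(60m)$. Let $\Gamma\ni0$ be close enough to an $(m-1)$-plane in $C^{1,\mathrm{Dini}}$, and let $\{M_t\}$ be an integral Brakke flow with boundary $\Gamma$ in $B_1\times[-\Lambda,0]$. Suppose that
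\begin{enumerate}
\item $(0,0)\in\Sigma$;
\item $\displaystyle(4\pi\Lambda)^{-m/2}\int_{B_1}e^{-|x|^2/(4\Lambda)}\,dM_{-\Lambda}\le1-\delta$.
\end{enumerate}
Then, for some $\eta=\eta(m,d,\delta,\Lambda)>0$ and all $t\in(-\eta^2,0]$, the set $\Sigma_t\cap B_\eta$ is a $C^1$ graph with boundary $\Gamma\cap B_\eta$. If $\Gamma$ is close to a plane in $C^{1,\alpha}$, $0<\alpha<1$, then the graph is $C^{1,\alpha}$, with $\eta$ depending also on $\alpha$.
\end{theorem}

Let us comment on the statement. A half-plane has density $1/2$. Two half-planes meeting at an angle in $[2\pi/3,\pi)$ form a static flow with boundary, which is singular and has density $1$. The threshold therefore cannot be raised. The exponent $\alpha$ cannot be raised either, because the graph contains $\Gamma$. Without the Dini condition, even a minimal surface of density $1/2$ may have no tangent half-plane (Appendix~\ref{a:example}). Finally, since a Brakke flow may vanish suddenly, only backward regularity can hold.

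The main new ingredient concerns the possible tangent flows. These are described by \emph{shrinkers} whose boundary lies in a linear $(m-1)$-plane $\Gamma_0$ (Definition~\ref{d:shrinker}). The density is then the Gaussian area $F$ of the shrinker.

\begin{theorem}[Density gap]\label{t:gap}
Let $N\ne0$ be a shrinker relative to $\Gamma_0$. Then one of the following holds:
\begin{enumerate}
\item $N$ is a finite sum of half-planes bounded by $\Gamma_0$;
\item $N$ is a plane through the origin, with multiplicity one;
\item $F(N)>1$.
\end{enumerate}
In particular, if $F(N)<1$, then $N$ is a single half-plane with multiplicity one.
\end{theorem}

To prove it, we show that $F(N)$ is at least the probability that a random unit vector $e\perp\Gamma_0$ satisfies $e\cdot x>0$ somewhere on $N$. Hence $F(N)<1$ confines $N$ to a wedge, where shrinkers can be classified. The gap then lets us propagate the density bound to all scales, even for boundaries that are only $C^1$. An improvement of flatness completes the proof of Theorem~\ref{t:intro}.

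Theorem~\ref{t:gap} has two further consequences. For integral varifolds, the boundary regularity theorem of Allard \cite{A2} and Bourni \cite{Bo} applies at every point of density less than $1$ (Corollary~\ref{c:allard}). For White's standard flows, regularity persists slightly above density $1$ (Corollary~\ref{c:standard}).

The closest earlier result to Theorem~\ref{t:gap} is due to White \cite{W2} and concerns smoothly embedded shrinkers of codimension one with boundary $\Gamma_0$. He proves that the orientable ones are half-planes, also allowing a small singular set, and that the non-orientable ones have $F>1$. Both arguments rely on the topology of hypersurfaces. We do not know of an earlier proof of the gap for general singular shrinkers or in general codimension, even for cones. The classification in a wedge goes back to Allard \cite{A2} for cones and to White \cite{W1} for shrinking hypersurfaces.

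Our inequality is in the spirit of the normal bundle arguments of Almgren \cite{Al} and Brendle \cite{Br}. To allow singularities, we express it through the squared distance function, following Ambrosio and Soner \cite{AS}. The improvement of flatness follows the scheme of \cite{G}, which comes from Savin \cite{Sa}, and our barrier is a variant of the one in \cite[Section 5]{G}. We do not use the results of \cite{G}. We do use Brakke's interior regularity theorem \cite{B,KT}, in the end-time form of Stuvard and Tonegawa \cite{ST}; see also \cite{DGS}.

\subsection{Structure of the paper}
Sections~\ref{s:prelim} and \ref{s:prop} contain the definitions and the known facts that we need. Theorem~\ref{t:gap} is proved in Section~\ref{s:gap}. In Section~\ref{s:blow} we use it to describe all blow-ups at the boundary. The improvement of flatness is proved in Section~\ref{s:iof} and iterated in Section~\ref{s:final}. The appendices contain a measure-theoretic lemma and the example concerning the Dini condition.

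\section{Preliminaries, notation and definitions}\label{s:prelim}
We fix $1\le m<d$ and set $k=d-m$. All constants may depend on $m$ and $d$.

\subsection{Space-time and subspaces}
For $X=(x,t)$ and $Y=(y,s)$, we set
\[
\rho(X,Y)=|x-y|+|t-s|^{1/2},\qquad Q_r(X)=B_r(x)\times(t-r^2,t].
\]
Centers at the origin are omitted, and $Q^m_r$ is the analogous cylinder in $\RR^m\times\RR$. We identify a subspace with the orthogonal projection onto it, and we write $A:B=\trace(A^TB)$. The letters $S$ and $T$ denote linear $m$-planes.

Let $\Gamma_0=\Span\{\e_1,\dots,\e_{m-1}\}$, and let $\Sp^k$ be the unit sphere of $\Gamma_0^\perp$. For $x\in\RR^d$ we write
\[
x''=\Gamma_0x,\qquad z=x-x'',\qquad \ell=|z|,\qquad\sigma x=x''-z,\qquad x'=(x_1,\dots,x_m).
\]
Since the results are local, a boundary $\Gamma$ will be the graph of a $C^1$ function $\gamma$ from a ball of $\Gamma_0$ to $\Gamma_0^\perp$, with $|\nabla\gamma|\le1$. We set
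\[
\omega(r)=\sup_{|x''-y''|\le r}|\nabla\gamma(x'')-\nabla\gamma(y'')|,
\]
and we call $\Gamma$ of class $C^{1,\mathrm{Dini}}$ if $\int_0^1\omega(s)\,ds/s<\infty$.

\subsection{Integral Brakke flows with boundary}
Let $U\subset\RR^d$ be open. We denote by $\Vc(U,\Gamma)$ the set of integer $m$-rectifiable Radon measures $M$ on $U$ such that
\begin{equation}\label{e:first}
\int\dive_MV\,dM=-\int H\cdot V\,dM+\int_\Gamma\nu\cdot V\,d\Hc^{m-1}\qquad\text{for all }V\in C^1_c(U;\RR^d),
\end{equation}
for some $H\in L^1_{loc}(M)$ and some $\nu$ with $|\nu|\le1$. Here $\dive_MV=T_xM:\nabla V$. By \cite[\S5]{B}, $H\perp T_xM$ almost everywhere. If $\Gamma=\Gamma_0$, then $\nu\perp\Gamma_0$ almost everywhere, by \cite[\S3.1]{A2}.

\begin{definition}[{\cite{W1}}]
A family $\Mb=\{M_t\}_{t\in I}$ of Radon measures belongs to $\BF(U\times I,\Gamma)$ if $M_t\in\Vc(U,\Gamma)$ for a.e.\ $t$, the function $1+|H|^2$ is locally integrable for $dM_t\,dt$, and
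\begin{equation}\label{e:brakke}
\int u\,dM_t\Big|_{t=a}^{t=b}\le\int_a^b\!\int\big(-u|H|^2+H\cdot\nabla u+\de_tu\big)\,dM_t\,dt
\end{equation}
whenever $[a,b]\subset I$ and $0\le u\in C^1_c(U\times[a,b])$. The \emph{track} $\Sigma=\Sigma_\Mb$ is the closure in $U\times I$ of $\bigcup_t\supp M_t\times\{t\}$.
\end{definition}

We write $\Dc_r(\Mb-X)$ for the translated and parabolically dilated flow in which $Q_r(X)$ becomes $Q_1$. We say that $\Mb^j\to\Mb$ if the masses are locally uniformly bounded and $M^j_t\rightharpoonup M_t$ for every $t$. The domains of the $\Mb^j$ are allowed to exhaust that of $\Mb$.

\section{Properties of integral Brakke flows with boundary}\label{s:prop}
The results of this section are known. We state them in the form used below.

\subsection{Mass bounds and compactness}
The cut-off function
\begin{equation}\label{e:cutoff}
\varphi(x,t)=\big(1-R^{-2}(|x-x_0|^2+2m(t-a))\big)_+^3
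\end{equation}
satisfies $\de_t\varphi\le T:D^2\varphi$ for every $T$.

\begin{lemma}[Mass bound]\label{l:mass}
Let $\Mb\in\BF(B_R(x_0)\times[a,b],\Gamma)$ with $b-a\le R^2/(8m)$. Then
\[
M_b(B_{R/2}(x_0))\le8M_a(B_R(x_0))+CR^m.
\]
\end{lemma}
\begin{proof}
By \eqref{e:first} and \eqref{e:brakke},
\[
\int\varphi\,dM_t\Big|_a^b\le\int_a^b\!\int_\Gamma|\nabla\varphi|\,d\Hc^{m-1}\,dt\le CR^m.
\]
Moreover, $\varphi(\cdot,a)\le1$, and $\varphi(\cdot,b)\ge1/8$ on $B_{R/2}(x_0)$.
\end{proof}

\begin{lemma}[Compactness]\label{l:compact}
Let $\Mb^j\in\BF(U\times I,\Gamma^j)$ have locally uniformly bounded masses, and let $\gamma^j\to0$ in $C^1_{loc}$. Then a subsequence converges to some $\Mb\in\BF(U\times I,\Gamma_0)$. For every $0\le u\in C^2_c(U)$ and every compact time interval, there is $C$, independent of $j$, such that $M^j_t(u)-Ct$ is non-increasing on that interval.
\end{lemma}
\begin{proof}
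This is \cite[Theorem 10.1]{W1}, which follows \cite[\S7]{I}. We recall the argument, to show that the smoothness of $\Gamma^j$ plays no role.

Since $|\nabla u|^2\le Cu$, inequality \eqref{e:brakke} gives the last assertion and a local bound on $\iint|H^j|^2\,dM^j_t\,dt$. Helly's theorem gives a subsequence that converges at every time. For a.e.\ $t$, Fatou's lemma gives a further subsequence along which $\int|H^j|^2dM^j_t$ is locally bounded. Along any such subsequence the first variations are locally bounded, so the varifolds converge to an integral varifold \cite[6.4]{A1}. The limits of $H^jM^j_t$ and $\nu^j\Hc^{m-1}\rest\Gamma^j$ have the form $HM_t$ and $\nu\Hc^{m-1}\rest\Gamma_0$, with $H\in L^2_{loc}(M_t)$ and $|\nu|\le1$. Finally, \eqref{e:brakke} passes to the limit by the lower semicontinuity of $\int u|H|^2$ and Fatou's lemma.
\end{proof}

\subsection{Monotonicity}
For $t<0$, let $\Psi(x,t)=(-4\pi t)^{-m/2}e^{|x|^2/(4t)}$. We need Huisken's formula \cite{H} only for a flat boundary. There it can be combined with Allard's reflection \cite{A2}.

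\begin{lemma}[Reflected monotonicity]\label{l:mono}
Let $\Mb\in\BF(U\times[a,b],\Gamma_0)$, and let $\varphi$ be as in \eqref{e:cutoff}, with $x_0=0$ and $\overline{B_R}\subset U$. Given $y\in\RR^d$ and $s>b$, set $y_1=y$, $y_2=\sigma y$ and $\Psi_i=\Psi(x-y_i,t-s)$. Then
\[
\int\varphi(\Psi_1+\Psi_2)\,dM_t\Big|_a^b+\sum_{i=1}^2\int_a^b\!\int\varphi\Psi_i\Big|H-\frac{(x-y_i)^\perp}{2(t-s)}\Big|^2dM_t\,dt\le0.
\]
If $U=\RR^d$ and $M_a$ has polynomial growth, the same holds with $\varphi\equiv1$.
\end{lemma}
\begin{proof}
Let $\Phi=\Psi_1+\Psi_2$ and $V=\varphi\nabla\Phi-\Phi\nabla\varphi$. By symmetry, $V$ is tangent to $\Gamma_0$ along $\Gamma_0$. Hence $\int(\dive_{M_t}V+H\cdot V)\,dM_t=0$ for a.e.\ $t$. Add this to the right-hand side of \eqref{e:brakke} with $u=\varphi\Phi$. The claim follows from $\de_t\varphi\le T:D^2\varphi$, from $H\perp T_xM_t$, and from the identity
\[
\de_t\Psi+T:D^2\Psi+|T^\perp\nabla\Psi|^2/\Psi=0.
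\]
For the last assertion, let $R\to\infty$.
\end{proof}

\subsection{Interior regularity}
\begin{theorem}\label{t:interior}
Let $\Mb^j\to\Mb$ be integral Brakke flows without boundary in $U\times(a,0]$. Let $(y_j,s_j)\in\Sigma_{\Mb^j}$ converge to $(y,s)\in U\times(a,0]$.
\begin{enumerate}
\item[(i)] For every $r>0$, we have $M_t(B_r(y))>0$ for all $t<s$ close enough to $s$.
\item[(ii)] Suppose that $s_j=0$, that $S\cap U$ is connected, and that $M_t=\Hc^m\rest(S\cap U)$ for $t<0$. Then, on each compact subset of $U\times(a,0]$ and for large $j$, the track $\Sigma_{\Mb^j}$ is the graph over $S$ of a smooth solution $u_j$ of
\begin{equation}\label{e:mcf}
\de_tu=g^{ab}D_{ab}u,\qquad g_{ab}=\delta_{ab}+D_au\cdot D_bu.
\end{equation}
The multiplicity is one for $t<0$, and $u_j\to0$ with all derivatives.
\end{enumerate}
\end{theorem}

Part (i) follows from the clearing-out lemma \cite[Proposition 3.6]{T}. Part (ii) is the sequential form of \cite[Theorems 2.2 and 2.3]{ST}. Those theorems give the conclusion in a backward cylinder of fixed size around any point of the track. One applies them along a chain of cylinders starting from $(y_j,0)$, and then at earlier times.

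\section{The density gap}\label{s:gap}
In this section we prove Theorem~\ref{t:gap}. We normalize shrinkers at time $-1/2$.

\begin{definition}\label{d:shrinker}
A \emph{shrinker relative to $\Gamma_0$} is an integer $m$-rectifiable Radon measure $N$ on $\RR^d$ with $\sup_{R\ge1}R^{-m}N(B_R)<\infty$ and with $H=-x^\perp$ away from $\Gamma_0$, that is,
\begin{equation}\label{e:shrinker}
\int(\dive_NV-x\cdot V)\,e^{-|x|^2/2}\,dN=0\qquad\text{for all }V\in C^1_c(\RR^d\setminus\Gamma_0;\RR^d).
\end{equation}
Its Gaussian area is $F(N)=(2\pi)^{-m/2}\int e^{-|x|^2/2}\,dN$.
\end{definition}

Nothing is assumed about the first variation on $\Gamma_0$. The main estimate is the following.

\begin{proposition}[Gaussian area inequality]\label{p:ineq}
Let $N$ be a shrinker relative to $\Gamma_0$, and let
\[
p(N)=\frac{\Hc^k(\{e\in\Sp^k:\ e\cdot x>0\text{ for some }x\in\supp N\})}{\Hc^k(\Sp^k)}.
\]
Then $F(N)\ge p(N)$. If equality holds, then every connected component of $\supp N\setminus\Gamma_0$ is a component of $P\setminus\Gamma_0$, for some linear $m$-plane $P$.
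\end{proposition}

Throughout this section we write $Z=\supp N\cup\Gamma_0$ and
\[
r=\dist(\cdot,Z),\qquad q=\tfrac12r^2,\qquad O=\{r<\ell\}.
\]
Thus $r\le\ell$ everywhere, and $O$ is an open set that contains $\supp N\setminus\Gamma_0$. We also fix functions $\zeta_i\in C_c^\infty(\RR^d\setminus\Gamma_0;[0,1])$ such that $\ell|\nabla\zeta_i|\le C$ and $\zeta_i=1$ on $K_i=\{\ell\ge1/i\}\cap\overline{B_i}$.

\subsection{The squared distance function}
\begin{lemma}[Maximum principle]\label{l:max}
Let $f\in C^2$, and suppose that $f|_{\supp N}$ has a local maximum at $x_0\notin\Gamma_0$. Then the sum of the $m$ smallest eigenvalues of $D^2f(x_0)$ is at most $x_0\cdot\nabla f(x_0)$.
\end{lemma}
\begin{proof}
Subtracting $f(x_0)+|x-x_0|^4$, we may assume that the maximum is strict and equal to $0$. If the claim fails, then $T:D^2f-x\cdot\nabla f>0$ near $x_0$ for all $T$. For small $\lambda>0$, we may test \eqref{e:shrinker} with $(f+\lambda)_+^2\nabla f$, restricted to a small ball around $x_0$. The integrand is non-negative, and it is positive near $x_0$. This is a contradiction.
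\end{proof}

The function $q-|x|^2/2$ is concave. Therefore $q$ is twice differentiable almost everywhere, $D^2q\le I$, and the singular part of the distributional Laplacian $\Delta q$ is non-positive.

\begin{lemma}\label{l:dist}
If $q$ is twice differentiable at $x\in O$, then
\[
\trace D^2q(x)\le k+x\cdot\nabla q(x)-2q(x).
\]
If equality holds, then $D^2q(x)$ is an orthogonal projection of rank $k$.
\end{lemma}
\begin{proof}
Let $y=\nabla q(x)$, and let $A=D^2q(x)$ have eigenvalues $a_1\le\dots\le a_d\le1$. The point of $Z$ nearest to $x$ is $x_0=x-y$. It does not lie in $\Gamma_0$, because $x\in O$. If $x_0+v\in Z$ and $\lambda>0$, then
\[
q(x+v+\lambda Av)\le\tfrac12|y+\lambda Av|^2.
\]
Expanding the left-hand side at $x$, we obtain
\[
y\cdot v+\tfrac12P_\lambda(A)v\cdot v\le o(|v|^2),\qquad P_\lambda(a)=a+\lambda a^2(2+\lambda a-\lambda).
\]
Fix $\lambda$ so small that $P_\lambda$ is increasing on $[a_1,a_d]$ and $P_\lambda(a_i)\ge a_i+\lambda a_i^2$. Apply Lemma~\ref{l:max} to the quadratic polynomial above minus $\kappa|v|^2$, and let $\kappa\searrow0$. This gives
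\[
\sum_{i=1}^m(a_i+\lambda a_i^2)\le x_0\cdot y=x\cdot\nabla q-2q.
\]
The other $k$ eigenvalues are at most $1$, and both claims follow.
\end{proof}

We recover $F(N)$ from thin tubes around $Z$. Let $|B^k|$ be the volume of the unit ball of $\RR^k$.

\begin{lemma}\label{l:tube}
We have $\displaystyle\limsup_{\eps\searrow0}\eps^{-k}\int_{\{r<\eps\}}e^{-|x|^2/2}\,dx\le|B^k|(2\pi)^{m/2}F(N)$.
\end{lemma}
The proof is standard measure theory and is given in Appendix~\ref{a:tube}.

\subsection{Proof of Proposition~\ref{p:ineq}}
\textbf{Step 1: an identity.} By Lemma~\ref{l:dist},
\[
\mu=(k+x\cdot\nabla q-2q)\Lc^d-\Delta q
\]
is a non-negative measure on $O$. Let $\psi=|x|^2/2-q$. Since $|\nabla q|^2=2q$ almost everywhere, we have $\dive(e^{-\psi}\nabla q)=e^{-\psi}(k\Lc^d-\mu)$. Hence, for every Lipschitz $f$ with compact support in $O$,
\begin{equation}\label{e:parts}
\int fe^{-\psi}\,d\mu=\int(kf+\nabla f\cdot\nabla q)\,e^{-\psi}\,dx.
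\end{equation}

\textbf{Step 2: the weight.} Write $x=x''+\ell e$ with $e\in\Sp^k$, so that $dx=\ell^k\,dx''\,d\ell\,d\Hc^k(e)$. Let $h=\sqrt{\ell^2-r^2}$. Then $O=\{h>0\}$, $\psi=(|x''|^2+h^2)/2$, and
\[
h^2(x''+\ell e)=\sup_{y\in Z}\big(2\ell\,e\cdot y-|y-x''|^2\big).
\]
As a function of $\ell\ge0$, the right-hand side is convex and non-negative, and it vanishes at $0$. So $h$ is non-decreasing in $\ell$. It tends to infinity if $e\cdot y>0$ for some $y\in\supp N$, and it vanishes identically otherwise. Changing variables from $\ell$ to $h$, we find
\begin{equation}\label{e:count}
\int_O\ell^{-k}\,\de_\ell h\;e^{-\psi}\,dx=\tfrac12(2\pi)^{m/2}\,\Hc^k(\Sp^k)\,p(N).
\end{equation}

On $O$ we define
\[
G=c_k\int_{r/\ell}^1\frac{s^{k-1}}{\sqrt{1-s^2}}\,ds,\qquad c_k=\Big(\int_0^{\pi/2}\sin^{k-1}\theta\,d\theta\Big)^{-1}=\frac{2k|B^k|}{\Hc^k(\Sp^k)}.
\]
Then $0<G\le1$. Almost everywhere in $O$ we have $|\nabla r|=1$, and so
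\[
\nabla(r/\ell)\cdot\nabla r=\frac{\ell-r\,\de_\ell r}{\ell^2}=\frac{h\,\de_\ell h}{\ell^2}.
\]
Since $\sqrt{1-(r/\ell)^2}=h/\ell$, it follows that
\begin{equation}\label{e:weight}
-\nabla G\cdot\nabla q=c_k\,r^k\ell^{-k}\,\de_\ell h\ge0.
\end{equation}

\textbf{Step 3: the inequality.} Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $\eps<1$, set $w_\eps(r)=\max\{r,\eps\}^{-k}\chi(\eps r)$. Then $kw_\eps+rw_\eps'$ equals $k\eps^{-k}$ for $r<\eps$, and it is non-positive for $r>\eps$.

For $\lambda>0$, the function $f=(G-\lambda)_+\,w_\eps(r)\,\zeta_i$ is admissible in \eqref{e:parts}. We have $|\nabla q|\le\ell$ and $w_\eps(r)e^{-\psi}\le C_\eps e^{-|x|^2/2}$. By dominated convergence, the term containing $\nabla\zeta_i$ therefore vanishes as $i\to\infty$. We then let $\lambda\searrow0$. By \eqref{e:weight} and Fatou's lemma,
\[
\int_OGw_\eps e^{-\psi}\,d\mu+c_k\int_Or^kw_\eps\,\ell^{-k}\de_\ell h\;e^{-\psi}\,dx\le k\eps^{-k}e^{\eps^2/2}\int_{\{r<\eps\}}e^{-|x|^2/2}\,dx.
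\]
As $\eps\searrow0$, the functions $w_\eps$ increase and $r^kw_\eps\to1$ almost everywhere. Thus \eqref{e:count} and Lemma~\ref{l:tube} give
\begin{equation}\label{e:deficit}
0\le\sup_{\eps}\int_OGw_\eps e^{-\psi}\,d\mu\le k|B^k|(2\pi)^{m/2}\big(F(N)-p(N)\big).
\end{equation}

\textbf{Step 4: the equality case.} If $F(N)=p(N)$, then $\mu=0$ by \eqref{e:deficit}. So $\Delta q$ has no singular part in $O$, and by Lemma~\ref{l:dist} the matrix $D^2q$ is almost everywhere a projection of rank $k$. Hence $\Delta q=k$ in $O$, and $q$ is smooth there.

The entries of $D^2q$ are harmonic and $|D^2q|^2=k$, so $D^2q$ is locally constant. The equation $\mu=0$ now reads $x\cdot\nabla q=2q$. On each component of $O$ we therefore have $q=|P^\perp x|^2/2$ for a linear $m$-plane $P$. Since $\supp N\setminus\Gamma_0=O\cap\{q=0\}$, each component of this set is open and closed in some $P\setminus\Gamma_0$. \qed

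\subsection{Proof of Theorem~\ref{t:gap}}
\textbf{Step 1.} We first show that $N$ is a finite sum of half-planes bounded by $\Gamma_0$, provided that
\begin{equation}\label{e:book}
T_xN=\Gamma_0\oplus\RR z\qquad\text{for $N$-a.e.\ }x.
\end{equation}
In this case $x^\perp=0$, so $N$ is stationary away from $\Gamma_0$. Test with $fb$, where $b\in\Gamma_0$, and with $fz/\ell$. We get $\int\de_bf\,dN=\int\de_\ell f\,dN=0$ for all $f\in C^1_c(\RR^d\setminus\Gamma_0)$. In the coordinates $(x'',\ell,e)$, this means that $N=\Lc^{m-1}\otimes\Lc^1\otimes\varsigma$ for a finite measure $\varsigma$ on $\Sp^k$. The density of $N$ at $x''+\ell e$ is $\varsigma(\{e\})$. Since $N$ is integral, $\varsigma$ is a finite sum of Dirac masses.

\textbf{Step 2.} Next, we show that $p(N)<1$ implies \eqref{e:book}. The convex cone
\[
\{e\in\Gamma_0^\perp:\ e\cdot x\ge0\text{ on }\supp N\}
\]
has positive measure, so it has an interior point $e$. Then $e\cdot x\ge c\ell$ on $\supp N$ for some $c>0$. Given $a\in\Gamma_0^\perp$, set
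\[
f=\frac{a\cdot x}{e\cdot x},\qquad W=(e\cdot x)a-(a\cdot x)e=(e\cdot x)^2\nabla f.
\]
We have $x\cdot W=0$, and $T:\nabla W=0$ for every $T$. Test \eqref{e:shrinker} with $\zeta_i^2fW$, which is smooth near $\supp N$. The Cauchy--Schwarz inequality gives
\[
\int\zeta_i^2(e\cdot x)^2|T_xN\,\nabla f|^2e^{-|x|^2/2}\,dN\le4\int(a\cdot x)^2|\nabla\zeta_i|^2e^{-|x|^2/2}\,dN.
\]
The right-hand side tends to $0$ by dominated convergence. Hence, at $N$-a.e.\ $x$, we have $W\perp T_xN$ for every $a\in\Gamma_0^\perp$. Taking $a\perp z$ yields \eqref{e:book}.

\textbf{Step 3.} Suppose that $F(N)\le1$ and that \eqref{e:book} fails. By Step 2 and Proposition~\ref{p:ineq}, $F(N)=p(N)=1$. Since \eqref{e:book} fails, one of the planes $P$ given by that proposition does not contain $\Gamma_0$. Then $P\setminus\Gamma_0$ is connected, so $N\ge\Hc^m\rest P$. Equality holds because $F(N)=1$. \qed

\section{Blow-ups at the boundary}\label{s:blow}
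\subsection{Ancient flows}
\begin{proposition}[Liouville theorem]\label{p:liouville}
Let $\Mb\in\BF(\RR^d\times(-\infty,0],\Gamma_0)$ satisfy $M_t(B_R)\le CR^m$ for $R\ge\max\{2,\sqrt{-t}\}$. Suppose that
\[
\Theta=\lim_{t\to-\infty}\int\Psi(\cdot,t)\,dM_t<1.
\]
Then $t\mapsto M_t$ is non-increasing. Moreover, there are $t_*\in[-\infty,0]$ and a half-plane $S^+$ bounded by $\Gamma_0$ such that $M_t=\Hc^m\rest S^+$ for $t<t_*$ and $M_t=0$ for $t>t_*$.
\end{proposition}
\begin{proof}
The limit $\Theta$ exists by Lemma~\ref{l:mono}. By Lemma~\ref{l:compact}, $\Dc_{R_i}\Mb\to\Mb'$ for some $R_i\to\infty$, and the growth bound gives $\int\Psi\,dM'_t=\Theta$ for all $t<0$. By Lemma~\ref{l:mono}, almost every $M'_t$ is a dilation of a shrinker with Gaussian area $\Theta$. Theorem~\ref{t:gap} yields $\Theta\le1/2$.

Let $s<0$ be such that $0\ne M_s\in\Vc(\RR^d,\Gamma_0)$. For $M_s$-a.e.\ $y$ we have
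\[
\liminf_{\tau\searrow0}\int\Psi(x-y,-\tau)\,dM_s\ge1.
\]
Apply Lemma~\ref{l:mono} on $[t,s]$ with center $(y,s+\tau)$, and let $\tau\searrow0$. Then apply it before time $t$, with center $(y,s)$. For every $t<s$ we obtain
\[
1\le\int\big(\Psi(x-y,t-s)+\Psi(x-\sigma y,t-s)\big)\,dM_t\le2\Theta\le1.
\]
The integral is thus constant, so both dissipation terms in Lemma~\ref{l:mono} vanish.

Let $P$ be the affine hull of $\supp M_s\cup\sigma(\supp M_s)$. We use a countable dense set of points $y$ as above. For a.e.\ $t<s$ and $M_t$-a.e.\ $x$, it follows that
\[
H=\frac{(x-y)^\perp}{2(t-s)}\qquad\text{for all }y\in P.
\]
Since $\dim P\ge m$ and $M_t\neq0$, the space $P$ has dimension $m$ and is parallel to $T_xM_t$. The tangent planes of $M_t$ are then constant, and testing \eqref{e:first} with fields normal to $P$ gives $H=0$. Hence $\supp M_t\subset P$.

By the constancy theorem, the multiplicity of $M_t$ is constant on each component of $P\setminus\Gamma_0$. The two kernels have total integral $2$ over $P$ and total integral $1$ against $M_t$. So $\Gamma_0$ disconnects $P$, and $M_t$ is one of the two halves, with multiplicity one.

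Let $t_*$ be the supremum of such times $s$. We have shown that $H=0$ for a.e.\ $t$. Thus $M_t$ is non-increasing by \eqref{e:brakke}, and the conclusion follows.
\end{proof}

\subsection{Propagation of the density bound}
From now on we fix $0<\delta\le1/2$ and $0<\Lambda\le\delta/(60m)$. Constants may depend on both.

\begin{definition}
A flow $\Mb\in\BF(B_1\times[-\Lambda,0],\Gamma)$ is \emph{$\eps$-admissible} if $\gamma(0)=0$, $\nabla\gamma(0)=0$, $|\nabla\gamma|\le\eps$, and
\[
(0,0)\in\Sigma,\qquad\int_{B_1}\Psi(\cdot,-\Lambda)\,dM_{-\Lambda}\le1-\delta.
\]
\end{definition}

\begin{proposition}\label{p:blow}
Let $\Mb^j$ be $\eps_j$-admissible, with $\eps_j\to0$. Let $X_j=(x_j,t_j)\to(0,0)$ with $x_j\in\Gamma^j$ and $t_j\le0$, and let $r_j\searrow0$. Then a subsequence of $\Dc_{r_j}(\Mb^j-X_j)$ converges to a flow as in Proposition~\ref{p:liouville}.
\end{proposition}
\begin{proof}
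By Lemma~\ref{l:mass}, $M^j_t(B_{1/2})\le C$ for all $t$. The function $\varphi=(1-5|x|^2-10m(t+\Lambda))_+^3$ is supported in $B_{1/2}$, and $\varphi(0,0)\ge1-\delta/2$. For $0<r\le r_0=\sqrt{\Lambda/2}$, set
\[
\Theta_j(r)=\int\varphi(x,t_j-r^2)\,\Psi(x-x_j,-r^2)\,dM^j_{t_j-r^2}.
\]
We call $r$ \emph{good} for $j$ if $\Theta_j(r)\le1-3\delta/4$, and \emph{bad} otherwise.

\textbf{Step 1: if $\lambda_j\to\lambda\in(0,r_0]$, then $\limsup\Theta_j(\lambda_j)\le1-\delta$.} We may assume that $\Mb^j\to\Mb$ in $B_{1/2}\times[-\Lambda,0]$. Let $u=(\varphi\Psi)(\cdot,-\lambda^2)$. By the last assertion of Lemma~\ref{l:compact}, for $-\Lambda<s<-\lambda^2$,
\[
\limsup\Theta_j(\lambda_j)=\limsup M^j_{t_j-\lambda_j^2}(u)\le M_s(u)+C(-\lambda^2-s).
\]
By Lemma~\ref{l:mono}, $\int(\varphi\Psi)(\cdot,s)\,dM_s\le1-\delta$. It remains to let $s\nearrow-\lambda^2$.

\textbf{Step 2.} Suppose that $\lambda_j\to0$ and that all radii in $[2\lambda_j,r_0]$ are good for $j$. We claim that, along a subsequence, $\Dc_{\lambda_j}(\Mb^j-X_j)$ converges to a flow as in Proposition~\ref{p:liouville}, and that $\lim\Theta_j(\lambda_j)\le1/2$.

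Near $(0,0)$ we have $\varphi\ge1/2$. So, if $R\ge2\lambda_j$ is smaller than a fixed constant, the bound $\Theta_j(R)\le1$ gives $M^j_{t_j-R^2}(B_{\sqrt{8m}R}(x_j))\le CR^m$. We apply Lemma~\ref{l:mass} for these $R$, and the bound on $M^j_t(B_{1/2})$ for larger $R$. This gives
\[
M^j_t(B_R(x_j)\cap B_{1/2})\le CR^m\qquad\text{for }t\le t_j\text{ and }R\ge\max\{2\lambda_j,\sqrt{t_j-t}\}.
\]
Hence the rescaled flows subconverge to a flow $\Mb$ with the required growth. The same bound controls the Gaussian tails, so
\[
\Theta_j(\lambda_jr)\to\varphi(0,0)\int\Psi(\cdot,-r^2)\,dM_{-r^2}\qquad\text{for every }r>0.
\]
Taking $r\ge2$, we find $\Theta\le(1-3\delta/4)/(1-\delta/2)<1$. Thus Proposition~\ref{p:liouville} applies. Taking $r=1$, we get $\lim\Theta_j(\lambda_j)\le1/2$.

\textbf{Step 3.} Suppose that bad radii exist for infinitely many $j$. Choose a bad $\lambda_j$ such that $2\lambda_j$ exceeds all bad radii. Then $\lambda_j\to0$ by Step 1, and Step 2 contradicts $\Theta_j(\lambda_j)>1-3\delta/4\ge5/8$. So all radii are good for large $j$. We conclude by Step 2 with $\lambda_j=r_j$.
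\end{proof}

\begin{corollary}\label{c:smooth}
In Proposition~\ref{p:blow}, suppose also that there are $(y_j,t_j)\in\Sigma_{\Mb^j}$ with $y_j''=x_j''$ and $|y_j-x_j|=r_j$. Then, along a subsequence, the rescaled tracks converge to $\overline{S^+}\times(-\infty,0]$ locally in the Hausdorff distance on $\RR^d\times(-\infty,0]$. Away from $\Gamma_0$, they converge as in Theorem~\ref{t:interior}(ii).
\end{corollary}
\begin{proof}
We may assume that $(y_j-x_j)/r_j\to e\in\Sp^k$. By Theorem~\ref{t:interior}(i), $t_*=0$ and $e\in S^+$. For the same reason, every limit point of the tracks lies in $\overline{S^+}\times(-\infty,0]$. Now apply Theorem~\ref{t:interior}(ii) in $U=\{x\cdot e>0\}$.
\end{proof}

\subsection{The track near the boundary}
For $Y=(y,s)$ we define
\[
\hat y=y''+\gamma(y''),\qquad\hat Y=(\hat y,s),\qquad\varrho(y)=|y-\hat y|,\qquad\Pi(Y)=(y'',\varrho(y),s).
\]

\begin{proposition}\label{p:structure}
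There are $\eps_1,\eta_1>0$ such that every $\eps_1$-admissible flow has the following properties.
\begin{enumerate}
\item[(i)] Let $Y=(y,s)\in\Sigma\cap Q_{4\eta_1}$ and $r=\varrho(y)>0$. In $Q_{1/2}$, the track of $\Dc_r(\Mb-Y)$ is the graph over $\Gamma_0\oplus\RR(y-\hat y)$ of a smooth solution of \eqref{e:mcf} with $C^3$ norm at most $1/100$. The multiplicity is one at negative times.
\item[(ii)] Let $W=\{|x''|<\eta_1\}\times[0,\eta_1)\times(-\eta_1^2,0]$. Then $\Pi$ maps $\Sigma\cap\Pi^{-1}(W)$ homeomorphically onto $W$.
\end{enumerate}
\end{proposition}
\begin{proof}
We claim that, if $\eps_1$ and $\eta_1$ are small, every $Y$ as in (i) satisfies (i) and two further properties:
\begin{itemize}
\item $Y$ is the only point of $\Sigma$ with image $\Pi(Y)$;
\item $\Pi(\Sigma)$ contains a backward cylinder centered at $\Pi(Y)$.
\end{itemize}
Otherwise, we take a sequence of counterexamples $Y_j\to(0,0)$ with $\eps_j\to0$, and we apply Corollary~\ref{c:smooth} with $X_j=\hat Y_j$ and $r_j=\varrho(y_j)$. Away from $\Gamma_0$, the rescaled tracks are graphs that converge smoothly to $S^+\times(-\infty,0]$. In these graph coordinates, the rescaled maps $\Pi$ preserve time and converge to the identity in $C^1_{loc}$. All three properties therefore hold for large $j$, and the claim is proved.

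Let $D=\{|x''|<\eta_1\}\times(0,\eta_1)$ and $t\in(-\eta_1^2,0]$. The slice of $\Pi(\Sigma)$ at time $t$ is closed in $D$, and it is open in $D$ by the claim. So it either contains $D$ or misses $D$. Let $J$ be the set of times at which it contains $D$. Then $J$ is closed in $(-\eta_1^2,0]$, and it contains a left neighborhood of each of its points.

Moreover, $0\in J$. If not, then $\Sigma\cap Q_r\subset\Gamma\times\RR$ for some $r>0$. This gives $M_t(B_r)=0$ for a.e.\ $t\in(-r^2,0]$, and then for every such $t$ by \eqref{e:brakke}. That contradicts $(0,0)\in\Sigma$.

Hence $J=(-\eta_1^2,0]$. Since $\Sigma$ is closed, its image also contains the points of $W$ with $\varrho=0$. The map in (ii) is thus a proper continuous bijection.
\end{proof}

\section{Improvement of flatness}\label{s:iof}
For $X=(x,t)$ with $x\in\Gamma$, we measure flatness by
\[
\Eb(X,r)=\min_{T\supset T_x\Gamma}\ \sup_{(y,s)\in\Sigma\cap Q_r(X)}\frac{|T^\perp(y-x)|}{r}.
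\]
We denote a minimizing plane by $T(X,r)$.

\begin{proposition}[Improvement of flatness]\label{p:iof}
For every $\beta\in(0,1)$ there are $\theta\in(0,1/8]$, $\eps_2\in(0,\eps_1]$, $\eta_2\in(0,\eta_1/4]$ and $C$ with the following property. If $\Mb$ is $\eps_2$-admissible, $X\in(\Gamma\times\RR)\cap Q_{\eta_2}$ and $r\le\eta_2$, then
\[
\Eb(X,\theta r)\le\theta^\beta\Eb(X,r)+C\omega(r).
\]
\end{proposition}
\begin{proof}
The constant $\theta$ depends only on $m$, $d$ and $\beta$, and it is chosen in Step 3.

\textbf{Step 1: blow-up.} If the statement fails, there are $1/j$-admissible flows, boundary points $X_j\to(0,0)$ and radii $r_j\to0$ such that
\begin{equation}\label{e:fail}
\Eb(X_j,\theta r_j)>\theta^\beta E_j+j\,\omega_j(r_j),\qquad\text{where }E_j=\Eb(X_j,r_j).
\end{equation}
The left-hand side is at most $E_j/\theta$. So $E_j>0$ and $\omega_j(r_j)/E_j\to0$.

Let $\Sigma^j$ and $\Gamma^j$ now denote the track and the boundary of $\Dc_{r_j}(\Mb^j-X_j)$. By Proposition~\ref{p:structure}(ii), Corollary~\ref{c:smooth} applies. Hence $E_j\to0$, and $T(X_j,r_j)$ converges to the plane that contains $S^+$. After rotations, we may assume that
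\[
T_0\Gamma^j=\Gamma_0,\qquad T(X_j,r_j)=S=\Span\{\e_1,\dots,\e_m\},\qquad S^+=S\cap\{x_m>0\}.
\]
Then there are $\tau_j\searrow0$ such that
\[
|S^\perp x|\le E_j\ \text{ and }\ x_m\ge-\tau_j\quad\text{on }\Sigma^j\cap Q_1,\qquad|S^\perp x|\le\tau_jE_j\quad\text{on }\Gamma^j\cap B_1.
\]

\textbf{Step 2: a barrier.} We claim that, for large $j$,
\begin{equation}\label{e:barrier}
|S^\perp x|^2\le E_j^2\big(\tau_j^2+64m(x_m+\tau_j)\big)\qquad\text{on }\Sigma^j\cap Q_{1/4}.
\end{equation}
Fix $(\bar x,\bar t)\in\Sigma^j\cap Q_{1/4}$. Let $w=x_m+\tau_j$ and
\[
b=\tau_j^2+16\big(|x''-\bar x''|^2+\bar t-t\big)+64m\big(w-w^2/4\big),\qquad f=E_j^{-2}|S^\perp x|^2-b.
\]
We consider $f$ on the compact set
\[
K=\Sigma^j\cap Q_1\cap\{|x''-\bar x''|\le1/4,\ x_m\le1/2,\ \bar t-1/16\le t\le\bar t\}.
\]
We have $f\le0$ at points of $\Gamma^j$. We also have $f\le0$ where $|x''-\bar x''|=1/4$, $x_m=1/2$ or $t=\bar t-1/16$, because $b\ge1$ there.

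At any other point of $K$, the flow is smooth in a backward neighborhood, by Proposition~\ref{p:structure}(i). A positive maximum of $f$ would therefore give $\de_tf-T:D^2f\ge0$, where $T$ is the tangent plane. On the other hand, $\de_tb-S:D^2b=16$, and the matrix $S-STS$ is non-negative with trace $T:S^\perp$. Since $b$ depends only on $(x',t)$, we get
\[
\de_tf-T:D^2f\le-16+(C-2E_j^{-2})\,T:S^\perp<0
\]
for large $j$. So $f(\bar x,\bar t)\le0$, which proves \eqref{e:barrier}.

\textbf{Step 3: linearization.} On compact subsets of $Q_1^m\cap\{x_m>0\}$, the track $\Sigma^j$ is the graph of a solution $u_j$ of \eqref{e:mcf}, and $u_j\to0$ smoothly. The functions $u_j/E_j$ are bounded by $1$. They solve linear equations whose coefficients $g^{ab}$ converge smoothly to $\delta^{ab}$. By Schauder estimates, a subsequence converges locally uniformly to a solution $v$ of the heat equation.

We have $|v|\le1$, and \eqref{e:barrier} gives $|v|^2\le64m\,x_m$ in $Q^m_{1/4}\cap\{x_m>0\}$. So the odd extension of $v$ solves the heat equation in $Q^m_{1/4}$. With $a=\de_mv(0,0)$ and $C_0=C_0(m,d)$, it follows that
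\[
|a|\le C_0,\qquad|v-x_ma|\le C_0\theta^2\quad\text{in }Q^m_\theta.
\]
Given a small $\lambda>0$, we use the uniform convergence where $x_m\ge\lambda$, and \eqref{e:barrier} where $x_m\le\lambda$. Letting $\lambda\searrow0$, we obtain
\[
\limsup_j\ E_j^{-1}\sup_{\Sigma^j\cap Q_\theta}|S^\perp x-E_jx_ma|\le C_0\theta^2.
\]
The plane $\{S^\perp x=E_jx_ma\}$ contains $\Gamma_0$. Hence $\Eb(X_j,\theta r_j)\le(C_0\theta+o(1))E_j$. This contradicts \eqref{e:fail} if $\theta$ is chosen so that $2C_0\theta\le\theta^\beta$.
\end{proof}

\section{$C^{1,\alpha}$ and $C^1$ regularity}\label{s:final}
We now prove the precise form of Theorem~\ref{t:intro}. Given $\beta\in(0,1)$, let
\[
\mathbf h=\min_{T\supset\Gamma_0}\ \sup_{(x,t)\in\Sigma}|T^\perp x|,\qquad\omega^*(r)=\mathbf h\,r^\beta+\int_0^1\min\{1,(r/s)^\beta\}\,\omega(s)\,\frac{ds}s.
\]
The height $\mathbf h$ is at most $1$, and it is not assumed to be small. The function $\omega^*(r)$ is non-decreasing, and $\omega^*(r)/r^\beta$ is non-increasing. Under the Dini condition, $\omega^*(r)\to0$ as $r\searrow0$.

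\begin{theorem}[Boundary regularity]\label{t:final}
For every $\beta\in(0,1)$ there are positive $\eps$, $\eta$ and $C$, depending only on $m,d,\delta,\Lambda,\beta$, with the following property. Let $\Mb$ be $\eps$-admissible, with $\int_0^1\omega(s)\,ds/s\le\eps$. Then, after a rotation that fixes $\Gamma_0$, there is a function
\[
u:\Omega=\{(x',t)\in Q^m_\eta:\ x_m\ge\gamma_m(x'')\}\to\RR^{d-m}
\]
such that $\Sigma\cap Q_\eta=\graph u\cap Q_\eta$, $u(0,0)=0$ and $\nabla u(0,0)=0$. Over $\{x_m=\gamma_m(x'')\}$, the graph lies in $\Gamma$. For distinct points $(x',t),(y',s)\in\Omega$ at parabolic distance $\rho$,
\begin{equation}\label{e:final}
|\nabla u(x',t)-\nabla u(y',s)|+\frac{|u(y',s)-u(x',t)-\nabla u(x',t)(y'-x')|}{\rho}\le C\omega^*(\rho).
\end{equation}
Moreover, $M_t=\Hc^m\rest\Sigma_t$ in $B_\eta\setminus\Gamma$ for $-\eta^2<t<0$.
\end{theorem}

If $\omega(r)\le Ar^\alpha$, we take $\beta=(1+\alpha)/2$ and find $\omega^*(r)\le C(\mathbf h+A)r^\alpha$ for $r\le1$. Then \eqref{e:final} gives $\|u\|_{C^{1,\alpha}}\le C(\mathbf h+A)$ in the parabolic H\"older norm. This is the estimate of \cite{G}, with the optimal exponent.

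\begin{proof}
\textbf{Step 1: boundary points.} Let $X\in(\Gamma\times\RR)\cap Q_{\eta_2}$. By Proposition~\ref{p:structure}(ii), $X\in\Sigma$, and so $\Eb(X,\eta_2)\le C(\mathbf h+\omega(\eta_2))$. We iterate Proposition~\ref{p:iof} along the radii $\theta^i\eta_2$, and we use the bound $\omega(r)r^{-\beta}\le C\int_r^{2r}\omega(s)s^{-1-\beta}ds$. For $r\le\eta_2$, this gives
\begin{equation}\label{e:decay}
\Eb(X,r)+\omega(r)\le C\tilde\omega(r),\qquad\tilde\omega(r)=r^\beta\Big(\mathbf h+\int_r^1\frac{\omega(s)}{s^{1+\beta}}\,ds\Big).
\end{equation}
Note that $\tilde\omega(r)/r^\beta$ is non-increasing and that $\tilde\omega(r)\le\omega^*(r)=\beta\int_0^r\tilde\omega(s)\,ds/s$.

Let $X_1=(x_1,t_1)$ be a boundary point in $Q_{\eta_2}$ with $Q_{r/2}(X_1)\subset Q_r(X)$. We claim that
\begin{equation}\label{e:planes}
|T(X,r)-T(X_1,r/2)|\le C\tilde\omega(r).
\end{equation}
By Proposition~\ref{p:structure}(ii), there is $e\in\Sp^k$ with $(x_1+re/4,t_1)\in\Sigma$. The vector $e$ is uniformly transversal to $T_{x_1}\Gamma$. By \eqref{e:decay}, both planes are then within $C\tilde\omega(r)$ of $T_{x_1}\Gamma\oplus\RR e$. This proves \eqref{e:planes}.

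We sum \eqref{e:planes} over dyadic radii, with $X_1=X$. It follows that $T_X=\lim_{r\searrow0}T(X,r)$ exists and that
\begin{equation}\label{e:limit}
|T_X-T(X,r)|\le C\omega^*(r).
\end{equation}

\textbf{Step 2: interior points.} Let $\eta_3\le\eta_2/100$. Let $Y=(y,s)\in\Sigma\cap Q_{\eta_3}$ with $r=\varrho(y)>0$, and let $T_Y$ be the tangent plane to $\Sigma_s$ at $y$. In the graph coordinates of Proposition~\ref{p:structure}(i), the restriction to $\Sigma$ of any affine function of $x$ solves $\de_tw=g^{ab}D_{ab}w$. Interior Schauder estimates therefore apply to it, with uniform constants at scale $r$.

First take $w=T(\hat Y,2r)^\perp(x-\hat y)$. By \eqref{e:decay}, $|w|\le Cr\omega^*(r)$ on $\Sigma\cap Q_{r/2}(Y)$. The gradient estimate and \eqref{e:limit} give
\begin{equation}\label{e:foot}
|T_Y-T(\hat Y,2r)|+|T_Y-T_{\hat Y}|\le C\omega^*(r).
\end{equation}
Next take $w=T_Y^\perp(x-y)$. By \eqref{e:foot} it satisfies the same bound, and it vanishes at $Y$ together with its spatial gradient. Let $Y_1=(y_1,s_1)\in\Sigma\cap Q_{r/8}(Y)$ and $\rho=\rho(Y,Y_1)$. The estimates for the higher derivatives of $w$ give
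\begin{equation}\label{e:twopoint}
|T_Y-T_{Y_1}|+\rho^{-1}|T_Y^\perp(y_1-y)|\le C\omega^*(\rho),
\end{equation}
where we used $\omega^*(r)\rho/r\le\omega^*(\rho)$.

\textbf{Step 3: all pairs of points.} We show that \eqref{e:twopoint} holds for all distinct $Y,Y_1\in\Sigma\cap Q_{\eta_3}$. Up to a change of $C$, the estimate is symmetric in the two points, so we may assume $s_1\le s$. By Step 2, we may also assume $\varrho(y)\le8\rho$. Then $\varrho(y_1)\le10\rho$, and $Q_{20\rho}(\hat Y)$ contains $Y$, $Y_1$ and $Q_{10\rho}(\hat Y_1)$.

Let $T=T(\hat Y,20\rho)$. By \eqref{e:planes}, \eqref{e:limit} and \eqref{e:foot}, both $T_Y$ and $T_{Y_1}$ are within $C\omega^*(\rho)$ of $T$. By \eqref{e:decay}, $|T^\perp(y_1-y)|\le C\rho\,\omega^*(\rho)$. This proves \eqref{e:twopoint}.

\textbf{Step 4: the graph.} Rotate so that $T_{(0,0)}=S=\Span\{\e_1,\dots,\e_m\}$. We have $\omega^*(r)\le r^\beta+\eps$, and the constants above do not depend on $\eps\le\eps_2$ or on $\eta_3$. If $\eps$ and $\eta_3$ are small, then \eqref{e:twopoint} gives
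\[
|T_Y-S|\le\tfrac1{100},\qquad|S^\perp(y_1-y)|\le\tfrac1{50}\rho(Y,Y_1)\qquad\text{on }\Sigma\cap Q_{\eta_3}.
\]
So $\Sigma\cap Q_{\eta_3}$ is the graph of a function $u$ over a subset of $S\times\RR$. The plane $T_Y$ is the graph of $\nabla u$, and \eqref{e:twopoint} becomes \eqref{e:final}.

It remains to identify the domain. Let $\eta=\eta_3/10$, $|x''|<\eta$ and $-\eta^2<t\le0$. By Proposition~\ref{p:structure}(ii), the points of $\Sigma_t$ over $x''$ with $\varrho<4\eta$ form a curve
\[
r\mapsto x''+\gamma(x'')+r\,e(x'',r,t),\qquad0\le r<4\eta,
\]
where $e(x'',r,t)\in\Sp^k$ is continuous for $r>0$. Since $|S^\perp e|\le1/50$, we have $|e\cdot\e_m|\ge3/4$. The sign is constant by connectedness, and after a further rotation it is positive. The $m$-th coordinate of the curve is then at least $\gamma_m(x'')$, and it takes every value in $[\gamma_m(x''),\eta]$. These curves contain all of $\Sigma\cap Q_\eta$. Hence $u$ is defined on $\Omega$, and $\Sigma\cap Q_\eta$ lies over $\Omega$.

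The assertion on the multiplicity follows from Proposition~\ref{p:structure}(i), applied at slightly later times.
\end{proof}

\subsection{Consequences}
We define the Gaussian density at $X=(x,t)$ by
\[
\Theta(X)=\liminf_{r\searrow0}\int_{B_R(x)}\Psi(y-x,-r^2)\,dM_{t-r^2}(y).
\]
It does not depend on the small radius $R$. With this convention, a regular boundary point has density $1/2$.

\begin{corollary}\label{c:point}
Let $\Mb\in\BF(U\times(a,b],\Gamma)$, with $\Gamma$ of class $C^{1,\mathrm{Dini}}$. If $X\in\Sigma\cap(\Gamma\times\RR)$ and $\Theta(X)<1$, then $\Sigma$ is a $C^1$ graph with boundary $\Gamma$ in some $Q_r(X)$. If $\Gamma$ is $C^{1,\alpha}$ with $0<\alpha<1$, then so is the graph.
\end{corollary}
\begin{proof}
Choose $\delta\le1/2$ with $\Theta(X)<1-\delta$, and let $\Lambda=\delta/(60m)$. For a suitable small $r$, a rotation of $\Dc_r(\Mb-X)$ satisfies the assumptions of Theorem~\ref{t:final}.
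\end{proof}

\begin{corollary}[Allard's threshold]\label{c:allard}
Let $m\ge2$, and let $\Gamma$ be $C^{1,\alpha}$. Let $M$ be an integral $m$-varifold whose first variation, on fields that vanish on $\Gamma$, is given by some $H\in L^p(M)$ with $p>m$. If the density of $M$ at $x\in\Gamma\cap\supp M$ is less than $1$, then it equals $1/2$. Consequently, $\supp M$ is a $C^{1,\beta}$ manifold with boundary near $x$, for some $\beta>0$.
\end{corollary}
\begin{proof}
By the boundary monotonicity formula (\cite[\S3]{A2}, \cite[Section 3]{Bo}), $M$ has a non-zero integral tangent cone at $x$ that is stationary away from $T_x\Gamma$. Such a cone is a shrinker relative to $T_x\Gamma$, and its Gaussian area equals its density. By Theorem~\ref{t:gap}, the density is $1/2$. Now apply \cite[Theorem 4.4]{Bo}.
\end{proof}

A flow with smooth boundary is \emph{standard} in the sense of \cite{W1} if two conditions hold. Almost every $M_t$ has boundary $\Gamma$ modulo $2$, and the flow is smooth near each point where a tangent flow is a plane or a half-plane of multiplicity one. Limits of standard flows are standard \cite[Sections 10 and 13]{W1}.

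\begin{corollary}[Standard flows]\label{c:standard}
There is $c=c(m,d)>0$ such that a standard flow in $U\times(a,b)$ is smooth near every $X\in\Sigma\cap(\Gamma\times\RR)$ with $\Theta(X)<1+c$.
\end{corollary}
\begin{proof}
If $\Theta(X)<1$, then by Theorem~\ref{t:final} the tangent flow at $X$ is a half-plane of multiplicity one. It therefore suffices to exclude a sequence of standard flows and boundary points with densities $\Theta_j\ge1$ and $\Theta_j\to1$.

After rotations, their tangent flows are standard, have boundary $\Gamma_0$, and satisfy $\int\Psi\,dM^j_t=\Theta_j$ for all $t<0$. By Lemma~\ref{l:mass}, $M^j_t(B_R)\le CR^m$ for $R\ge\sqrt{-t}$. A subsequence thus converges to a standard flow with $\int\Psi\,dM_t=1$ for all $t<0$. By Lemma~\ref{l:mono} and Theorem~\ref{t:gap}, almost every $M_t$ is a plane or a sum of two half-planes. Its boundary modulo $2$ is then zero, which is a contradiction.
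\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:tube}}\label{a:tube}
Away from $\Gamma_0$ we have $|H|\le|x|$. By the monotonicity formula \cite[\S17]{Si},
\begin{equation}\label{e:lower}
N(B_s(y))\ge c\,e^{-|y|}s^m\qquad\text{for }y\in\supp N\text{ and }s\le\min\{1,\ell(y)\}.
\end{equation}
In particular, $\supp N\setminus\Gamma_0$ is countably $\Hc^m$-rectifiable and $\Hc^m\rest\supp N\le N$.

We use \cite[Theorem 2.104]{AFP}, which states the following. Let $E$ be compact and countably $\Hc^m$-rectifiable. Suppose that some Radon measure, absolutely continuous with respect to $\Hc^m$, gives mass at least $cs^m$ to every ball of radius $s<1$ centered in $E$. Then
\[
\eps^{-k}\Lc^d(\{\dist(\cdot,E)<\eps\})\to|B^k|\Hc^m(E)\qquad\text{as }\eps\searrow0.
\]

Let $K$ be compact and disjoint from $\Gamma_0$. By \eqref{e:lower}, the theorem applies to $E=\supp N\cap K'$, where $K'$ is a small compact neighborhood of $K$. Letting $K'$ decrease to $K$, we get
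\[
\limsup_{\eps\searrow0}\eps^{-k}\Lc^d(K\cap\{r<\eps\})\le|B^k|N(K).
\]
We take $K=K_i\cap\{e^{-|x|^2/2}\ge\lambda\}$ and integrate over $\lambda\in(0,1)$. This proves the bound of Lemma~\ref{l:tube} for the part of the integral over $K_i$.

The set $\{\ell<2\eps\}$ contributes at most $C\eps$, since $\Gamma_0$ has codimension $k+1$. If $r(x)<\eps$ and $\ell(x)\ge2\eps$, then \eqref{e:lower} gives $N(B_{2\eps}(x))\ge ce^{-|x|}\eps^m$. By Fubini's theorem, for small $\eps$ the remaining part is at most
\[
C\eps^{-d}\int_{\RR^d\setminus K_i}e^{|x|-|x|^2/2}N(B_{2\eps}(x))\,dx\le C\int_{\RR^d\setminus K_{i-1}}e^{-|y|^2/4}\,dN(y).
\]
This tends to $0$ as $i\to\infty$, because $N(\Gamma_0)=0$ and $N$ has polynomial growth. \qed

\section{The Dini condition cannot be dropped}\label{a:example}
Let $\omega_0$ be a modulus of continuity such that $\omega_0(s)/\sqrt s$ is non-increasing and $\int_0^1\omega_0(s)\,ds/s=\infty$. An example is $\omega_0(s)=1/(2+\log(1/s))$. We construct a minimal surface in $\RR^3=\RR\times\mathbb C$ whose boundary satisfies $\omega\le C\omega_0$, and which has density $1/2$ but no tangent half-plane at the origin.

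For $w=w_1+iw_2$ with $w_2\ge0$ and $0<|w|<1$, consider the holomorphic function
\[
\vartheta(w)=a+ib=\int_0^1\frac{\omega_0(s)}{s-iw}\,ds.
\]
Since $|s-iw|^2\ge s^2+|w|^2$, we have
\begin{equation}\label{e:theta}
|b|+|w||\vartheta'|\le2|w|\int_0^1\frac{\omega_0(s)}{s^2+|w|^2}\,ds\le C\omega_0(|w|).
\end{equation}
By Fatou's lemma, $a\to\infty$ as $w\to0$. Define a Lipschitz map $f$ by $f(0)=0$ and
\[
\de_1f=(1,\ ie^{ia}\sinh b),\qquad\de_2f=(0,\ e^{ia}\cosh b).
\]
The Cauchy--Riemann equations show that this system is integrable and that $f$ is harmonic. The two vectors are orthogonal and have length $\cosh b$. So $f$ is a minimal immersion.

By \eqref{e:theta}, as $r\searrow0$,
\[
r^{-1}f(rw)-\big(w_1,\ e^{ia(ir)}w_2\big)\to0,
\]
locally uniformly, and in $C^1$ away from $w=0$. Hence $f$ is an embedding near $0$, and its image has density $1/2$ there. Since $a(ir)\to\infty$, every half-plane bounded by $\RR\times\{0\}$ is a tangent cone.

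The boundary is the graph of a function $\gamma$ with $\gamma'=ie^{ia}\sinh b$. By \eqref{e:theta},
\[
|\gamma'(w_1)|+|w_1||\gamma''(w_1)|\le C\omega_0(|w_1|),
\]
so $\omega\le C\omega_0$. By the divergence theorem, the surface is a static integral Brakke flow with this boundary. After a dilation, it satisfies every assumption of Theorem~\ref{t:final} with $\delta=1/4$, except for the Dini condition. Products with $\RR^{m-2}$ give examples for all $m\ge2$.

\begin{thebibliography}{99}
\bibitem{A1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{A2} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.
\bibitem{Al} F. Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. 35 (1986), 451--547.
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
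\bibitem{AS} L. Ambrosio and H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. 43 (1996), 693--737.
\bibitem{Bo} T. Bourni, \emph{Allard-type boundary regularity for $C^{1,\alpha}$ boundaries}, Adv. Calc. Var. 9 (2016); arXiv:1008.4728.
\bibitem{B} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{Br} S. Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. 75 (2022), 449--454.
\bibitem{DGS} G. De Philippis, C. Gasparetto and F. Schulze, \emph{A short proof of Allard's and Brakke's regularity theorems}, arXiv:2306.02490.
\bibitem{G} C. Gasparetto, \emph{Epsilon-regularity for the Brakke flow with boundary}, arXiv:2206.08830.
\bibitem{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
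\bibitem{I} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.
\bibitem{KT} K. Kasai and Y. Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations 50 (2014), 1--68.
\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.
\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{End-time regularity theorem for Brakke flows}, Math. Ann. (2024); arXiv:2212.07727.
\bibitem{T} Y. Tonegawa, \emph{Brakke's mean curvature flow: an introduction}, Springer, 2019.
\bibitem{W1} B. White, \emph{Mean curvature flow with boundary}, Ars Inveniendi Analytica (2021), Paper No. 4.
\bibitem{W2} B. White, \emph{Boundary singularities in mean curvature flow and total curvature of minimal surface boundaries}, arXiv:2106.06893.
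\end{thebibliography}
\end{document}
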